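\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}[Theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\Kb}{\overline{\mathcal K}}
\newcommand{\PP}{\mathcal P}
\newcommand{\Co}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\as}{\mathfrak{as}}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\hh}{\mathfrak h}
\newcommand{\mm}{\mathfrak m}
\newcommand{\oo}{\mathfrak o}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\fp}{f.p.}
\DeclareMathOperator{\re}{Re}
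\DeclareMathOperator{\im}{Im}
\title{Renormalization of OPE-algebras in a system of analytic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\centerline{INTRODUCTION}
\medskip

This paper concerns the deformations of an operator product expansion (OPE) on $\RR^d$. The expected picture goes back to the Batalin--Vilkovisky formalism and to Kontsevich \cite[\S5.1]{K}. It has two parts:

1) the de Rham complex of local observables is a homotopy $d$-algebra (Conjecture 6 of \cite{K}), and hence a shifted homotopy Lie algebra;

2) the solutions of its Maurer--Cartan equation, called the Master equation, deform the theory.

Tamarkin \cite{T} constructed the Lie structure and the deformations for even $d\ge4$ and rational singularities. His Bogolyubov--Parasyuk theorem lifts a cofibrant OPE-algebra to a resolution of the system of rational functions. The deformed algebra is then defined over a further abstract system. He relates that system to real-analytic functions only through correspondences, because no system of such functions large enough to receive it was available. He leaves open the construction of such a system, the $d$-algebra structure, and the existence of strict isomorphisms between different regularizations.

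We work in every dimension $d\ge2$, with a system $\langle\A\rangle$ of real-analytic functions that contains all complex powers and logarithms of distances. No cofibrancy is assumed. We prove three theorems.

First, the de Rham complex of every OPE-algebra over $\langle\A\rangle$ is a homotopy $d$-algebra (Theorem \ref{thA}). This is Kontsevich's conjecture, with the notion of OPE made precise as in Section \ref{ope}. Its hypothesis of dilation invariance is not needed.

Second, every solution of the Master equation gives a strictly associative OPE-algebra \emph{over the same system} $\langle\A\rangle$. Different regularizations give strictly isomorphic results after a change of coupling constants (Theorem \ref{thB}).

Third, for the free boson the Lie algebra accounts for \emph{all} deformations. Isomorphism classes of formal deformations of its OPE correspond bijectively to gauge classes of Lagrangians modulo constants (Theorem \ref{thC}). This converse is false for general OPE-algebras.

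The main point is that $\langle\A\rangle$ is closed under Hadamard's finite part integral over one point. It follows that its de Rham cohomology is that of the real configuration spaces. In particular every integrand is a total derivative, and the renormalized multiple integrals can be defined by the Stokes formula. Their factorization then follows from their uniqueness.

Let us compare this with other work. Hollands \cite{H} described perturbations of an OPE by a cohomology of Hochschild type. Holland and Hollands \cite{HH} proved associativity of the OPE of the four-dimensional $\varphi^4$ theory, using a recursion by subtracted one-point integrals, and so obtained a nontrivial unobstructed class. They prove convergence of their expansions, whereas ours are asymptotic. In the asymptotic setting, Theorem \ref{thB} treats any initial theory and any interaction, and Theorem \ref{thC} determines all the classes. Homotopy Lie algebras of interactions appear in \cite{F,GKW}. Little disks structures for topologically twisted theories are constructed in \cite{ES}, and the topological-holomorphic case is studied in \cite{LYZ}. A logarithmic de Rham model of the little $2$-disks is given in \cite{DPP}.

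Several ideas are borrowed. The notions of system and of OPE-algebra over a system are adapted from \cite{T}. Nikolov \cite{N} reduced renormalization cocycles to the de Rham cohomology of configuration spaces, and both \cite{N} and \cite{T} point out that the surplus cohomology of rational functions should be killed by adjoining transcendental ones. Writing integrands as derivatives is the idea of differential renormalization \cite{FJL}. Formula \eqref{regions} below is a form of the expansion by regions \cite{BS}. We also use operadic twisting \cite{DW} and Kontsevich's graph integrals \cite{K,LV}. Our construction does not pass through the resolution of \cite{T}, and we do not compare our higher brackets with the ones defined there.

\section{Content of the paper}
Part I contains the definitions, two analytic propositions, and the statements of the theorems. Part II deduces the theorems from the two propositions. Part III proves the propositions and contains all the estimates.

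\bigskip
\centerline{\Large PART I: Systems, OPE, main theorems}

\section{The system $\langle\A\rangle$}
\subsection{Notations}
Let $V=\RR^d$, $d\ge2$, and $q(v)=\sum_i(v^i)^2$. Vector spaces of functions and observables are complex. Fix $\kappa\in[0,1]$. Let $S$ be a non-empty finite set. If $\kappa=0$, let $U_S\subset V^S$ be the space of configurations of distinct points. If $\kappa>0$, let $U_S$ be its connected complex neighbourhood
$$
U_S=\{x\in (V\otimes\Co)^S:\ |\im(x_s-x_t)|<\kappa|\re(x_s-x_t)|\text{ for }s\ne t\}.
$$
We have $\re q(x_s-x_t)>0$ on $U_S$. The choice $\kappa>0$ will give real-analytic functions and $\kappa=0$ smooth ones. All results hold for every $\kappa$.

A function has \emph{weight} $a\in\Co$ if $f(rx)=r^a\sum_{j=0}^kf_j(x)\log^jr$ for all $r>0$, for some $k$ and some functions $f_j$. Functions of different weights are linearly independent. A \emph{series} is a formal sum indexed by weights, with finitely many nonzero terms in each half-plane $\re a<\mathrm{const}$.

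For a non-empty $T\subset S$, called a \emph{cluster}, put $S/T=(S\setminus T)\sqcup\{*\}$. We allow $\#T=1$ and $T=S$. For $x\in U_{S/T}$ and $u\in U_T$, let $x\circ u$ consist of the points $x_s$, $s\notin T$, and $x_*+u_t$, $t\in T$.

\subsection{Expansions}
For $c\ge1$ and small $\e>0$, let $X_S(c,\e)\subset U_S$ be defined by
$$
|x_s|\le\e^{-c},\qquad |x_s-x_t|\ge\e^c,\qquad |\im(x_s-x_t)|\le\kappa(1-\tfrac1c)|\re(x_s-x_t)|\qquad(s\ne t).
$$
Let $Y_{S,T}(c,\e)\subset X_{S/T}(c,\e)\times X_T(c,\e)$ be defined by
$$
|u_t|\le\e^{1/c}|x_*-x_s|\qquad(t\in T,\ s\in S\setminus T).
$$
On this set $x\circ u\in X_S(2c,\e)$ when $\e$ is small. Estimates $O(\e^p)$ refer to $\e\to0$ and are uniform on the set in question.

A function $f$ on $U_S$ is \emph{moderate} if for each $c$ it is $O(\e^{-p})$ on $X_S(c,\e)$ for some $p$. An \emph{expansion of $f$ along $T$} is a series $\sum_bf_b(x,u)$, with $f_b$ of weight $b$ in $u$, such that for all $c,p$ and all sufficiently large finite sets $B\subset\Co$,
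\begin{equation}\label{exp}
f(x\circ u)-\sum_{b\in B}f_b(x,u)=O(\e^p)\quad\text{on }Y_{S,T}(c,\e).
\end{equation}

\subsection{Systems}
A \emph{system of functions} consists of spaces $\F_S=\bigoplus_a\F_{S,a}$ of moderate functions on $U_S$, graded by weight and compatible with bijections of finite sets, such that:

1) if $\#S=1$, then $\F_S$ consists of polynomials;

2) each $f\in\F_{S,a}$ has an expansion along each cluster $T$, with $f_b\in\F_{S/T,a-b}\otimes\F_{T,b}$.

The tensor product is the algebraic one. A sum of systems is a system. We define $\langle\A\rangle$ to be the \emph{largest} system.

\begin{Proposition}\label{basic}
1) The expansion $\as_Tf$ of $f\in\A_S$ along $T$ is unique. Expansions along disjoint clusters commute, and $(1\otimes\as_T)\as_{T'}=(\as_{T'/T}\otimes1)\as_T$ for $T\subset T'$.

2) The elements of $\A_S$ are smooth, and holomorphic if $\kappa>0$. The series $\as_{\{s\}}f$ is the Taylor series in $x_s$, and $\as_Sf$ is a finite sum equal to $f(x_*+u)$. The space $\A_S$ is stable under differentiation, and expansions can be differentiated termwise.

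3) The system is stable under products and under adding dummy variables, and expansions commute with both operations. It contains the polynomials, $q(x_s-x_t)^a$ for $a\in\Co$, and $\log q(x_s-x_t)$.
\end{Proposition}

\subsection{Integration over one point}
Let $f\in\A_{S\sqcup y}$, where $y$ denotes both an index and the corresponding point. For real $x$, integrate $f(x,y)$ over
$$
\{y\in V:\ |y-x_s|\ge\eta_s\ (s\in S),\quad |y|\le1/\eta_\infty\}.
$$
As the cutoffs $\eta$ tend to zero, the result is a finite combination of terms $\eta^b\log^j\eta$, each in one of the cutoffs, plus $o(1)$. Denote its constant term, the \emph{finite part}, by $Jf(x)$.

Put $\Omega_S=\A_S\otimes\Lambda(\dd x_s^i)$, and give $\dd x^i_s$ weight one. The maps $\as_T$ extend to chain maps by $\dd x_t\mapsto\dd x_*+\dd u_t$ for $t\in T$. The map $J$ extends to a weight-preserving fibre integration of forms, with the fibre differentials written on the left. Let $\sigma$ be the functional on $\Omega_{\{*,y\}}$ that integrates the component of weight zero over the sphere $x_*=0$, $|y|=1$. Define
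$$
\Res_s=(1\otimes\sigma)\as_{\{s,y\}},\qquad \Res_\infty=(\sigma\otimes1)\as_S .
$$
These are maps $\Omega_{S\sqcup y}\to\Omega_S$, and they send closed forms to closed forms.

\begin{Proposition}\label{integral}
The finite part defines maps $J:\A_{S\sqcup y,a}\to\A_{S,a+d}$. On functions and on forms,
\begin{equation}\label{regions}
\as_TJ=(J\otimes1)\as_T+(1\otimes J)\as_{T\sqcup y}
\end{equation}
for every cluster $T\subset S$. Moreover,
\begin{equation}\label{stokes}
J\dd-(-1)^d\dd J=\Res_\infty-\sum_{s\in S}\Res_s .
\end{equation}
\end{Proposition}

\section{OPE-algebras}\label{ope}
\subsection{Definition}
Let $(M,Q)$ be a complex. Write $\A_S\hot M$ for the space of series with terms in $\A_{S,a}\otimes M$. An \emph{OPE-algebra} structure on $M$ is a collection of chain maps
$$
\mu_S:M^{\otimes S}\to\A_S\hot M,
$$
compatible with bijections, such that $\mu_{\{s\}}(a)|_{x_s=0}=a$ and
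\begin{equation}\label{assoc}
\as_T\,\mu_S=\mu_{S/T}\circ_T\mu_T
\end{equation}
for every cluster $T$. Here $\circ_T$ denotes substitution into the input $*$.

Applying \eqref{assoc} with $\#T=1$ and with $T=S$ gives the following. There are commuting operators $\partial_1,\dots,\partial_d$ with $\mu_{\{s\}}=e^{x_s\cdot\partial}$. Applying $\partial_i$ to the input $s$ differentiates $\mu_S$ in $x^i_s$. Translating all points by $z$ multiplies $\mu_S$ by $e^{z\cdot\partial}$.

A \emph{unit} is a closed element $1\in M^0$ with $\partial_i1=0$ and $\mu_{S\sqcup y}(\,\cdot\,,1)=\mu_S$.

Throughout, $R$ is a local Artin $\Co$-algebra with maximal ideal $\mm$ and residue field $\Co$. A \emph{deformation} of $M$ is an $R$-multilinear OPE-algebra structure on $R\otimes M$ that reduces to the given one. Isomorphisms of deformations must reduce to the identity. Deformations over $\Co[[\lambda]]$ are understood order by order.

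\subsection{Examples}
\subsubsection{}\label{dmod}
Consider a quasi-coherent $\mathcal D$-module on $\Co^d$ with an OPE over the rational system of \cite{T}. Its global sections form an OPE-algebra in our sense: place the inputs at $z+x_s$ and expand at $z$. The coefficients belong to $\langle\A\rangle$ by Proposition \ref{basic}.

\subsubsection{The free boson}\label{boson}
Let $M$ be the polynomial algebra in the symbols $\phi_\alpha=\partial^\alpha\phi$, modulo the differential ideal generated by $\Delta\phi$. Write $a(x)=e^{x\cdot\partial}a$. Let $G$ be the multiple of $q^{1-d/2}$, or of $\log q$ if $d=2$, with $\Delta G=\delta$. The OPE is given by Wick's rule: $\mu_S$ is the product of the $a_s(x_s)$, summed over all sets of contractions between different inputs. A contraction replaces $\phi_\alpha(x_s)$ and $\phi_\beta(x_t)$ by $\partial_{x_s}^\alpha\partial_{x_t}^\beta G(x_s-x_t)$. Equation \eqref{assoc} is Taylor's formula.

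\subsection{The de Rham complex}
Put $\DR(M)=\Lambda(\theta^1,\dots,\theta^d)\otimes M$, with $\deg\theta^i=1$ and differential $Q+\sum\theta^i\partial_i$. Substituting $\theta+\dd x_s$ for $\theta$ in the input $s$ and applying $\mu_S$, we get
\begin{equation}\label{dr}
\DR(M)^{\otimes S}\to\Omega_S\hot\DR(M).
\end{equation}
These are chain maps, because $\sum_s(\theta+\dd x_s)\cdot\partial_{x_s}$ acts on $\mu_S$ as $\theta\cdot\partial+\dd$. They satisfy \eqref{assoc}, because both sides use the substitution $\theta+\dd x_*+\dd u_t$ for $t\in T$.

The complexes $\Omega_{S,0}$ of weight zero form a dg cooperad under the components of $\as_T$ of weights $(0,0)$. Let $\PP$ be the dual dg operad. It equals $\Co$ in arity one and has no operations of arity zero. By \eqref{dr}, $\DR(M)$ is a $\PP$-algebra, functorially in $M$.

\section{Main theorems}
We take the little $d$-disks operad with no operations of arity zero and only the identity in arity one.

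\begin{Theorem}\label{thA}
The operad $\PP$ is connected by quasi-isomorphisms to the operad of complex chains of the little $d$-disks. Thus $\DR(M)$ is a homotopy $d$-algebra for every OPE-algebra $M$.
\end{Theorem}

Put $W=\DR(M)[d]$. We shall choose operations $\ell_n\in\PP(n)$, $n\ge2$, which form an $L_\infty$-structure on $W[-1]$ and lift the Lie bracket of $H(\PP)$. They are symmetric of degree one on $W$. The \emph{Master equation} for $\gamma\in\mm\otimes W^0$ is
\begin{equation}\label{master}
\dd\gamma+\sum_{n\ge2}\frac1{n!}\ell_n(\gamma,\dots,\gamma)=0 .
\end{equation}
The coefficient $L\in\mm\otimes M^0$ of $\theta^1\cdots\theta^d$ in $\gamma$ is called the \emph{Lagrangian}. Write $[n]=\{1,\dots,n\}$.

\begin{Theorem}\label{thB}
There are operations $\ell_n$ as above and linear maps $I_{S,n}:\A_{S\sqcup[n]}\to\A_S$, independent of $M$, with $I_{S,0}=\mathrm{id}$ and $I_{S,1}=J$, which have the following properties.

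1) For every OPE-algebra $M$ and every solution $\gamma$ of \eqref{master}, the maps
\begin{equation}\label{ren}
\mu_S^\gamma=\sum_{n\ge0}\frac1{n!}\,I_{S,n}\,\mu_{S\sqcup[n]}(\,\cdot\,,L,\dots,L),
\end{equation}
together with a deformed differential $Q_\gamma$, define a deformation $M_\gamma$ of $M$ over $\langle\A\rangle$.

2) The construction depends on a choice of scheme (see \ref{schemes}). For two schemes there is a bijection $\gamma\mapsto\gamma'$ between the solutions of the two Master equations, and there are isomorphisms of deformations $M_\gamma\cong M'_{\gamma'}$.

3) If $M$ is concentrated in degree zero, then \eqref{master} holds for every Lagrangian, and gauge equivalent Lagrangians give isomorphic deformations.

4) If $M$ has a unit, the $L_\infty$-structure and all of the above descend to $\overline W=\DR(M/\Co1)[d]$.
\end{Theorem}

\begin{Theorem}\label{thC}
Let $M$ be the free boson in dimension $d\ge2$. For every $R$, the map $L\mapsto M_L$ is a bijection from the set of gauge equivalence classes of $L\in\mm\otimes(M/\Co)$ to the set of isomorphism classes of deformations of $M$ over $R$. In particular, deformations are unobstructed, and the space of classes of first-order deformations is $M/(\Co+\sum_i\partial_iM)$. Every deformation over $\Co[[\lambda]]$ comes from a Lagrangian.
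\end{Theorem}

Theorem \ref{thC} does not extend to all OPE-algebras; see \ref{counter}.

\bigskip
\centerline{\Large PART II: Exposition without estimates}

\section{De Rham cohomology of $\langle\A\rangle$}
Let $S,N$ be disjoint finite sets, not both empty. Let $\Omega(S,N)$ be the quotient of $\Omega_{S\sqcup N}$ by the ideal generated by the $\dd x^i_s$, $s\in S$. We call the points of $S$ \emph{fixed} and those of $N$ \emph{mobile}. Put $\A_\emptyset=\Co$. Let $\omega$ be the pull-back to $V\setminus0$ of the invariant volume form of mass one on the sphere, and put $\omega_{st}=\omega(x_s-x_t)$. These are closed forms of weight zero.

\begin{Proposition}\label{cohom}
Order $S\sqcup N$ so that $S$ comes first. Then $H(\Omega(S,N))$ is a free $\A_S$-module. A basis is formed by the products $\prod_{y\in N}\xi_y$, where each $\xi_y$ is either $1$ or $\omega_{yt}$ with $t<y$.
\end{Proposition}

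\begin{proof}
For fixed real $x_S$, these products are the standard basis of the cohomology of the space of $N$-configurations in $V\setminus\{x_s\}$, see \cite{C}. So they are independent, and we must show that they span. This is trivial if $N=\emptyset$. If $S=\emptyset$ and $\#N=1$, it is the polynomial Poincar\'e lemma. We now pass from $N$ to $N\sqcup y$.

Let $\mathcal E$ be the algebra of forms on $V\setminus0$ generated by $v^i$, $\dd v^i$, $q^{\pm1/2}$ and $\log q$. In polar coordinates it is the tensor product of $\Co[r^{\pm1},\log r,\dd r]$ and the polynomial forms on the sphere. The first factor has cohomology $\Co$. The second is a locally finite $SO(d)$-module, so its cohomology is computed by invariant forms. Hence $H(\mathcal E)=\Co\oplus\Co\omega$. For each $t\in S\sqcup N$, the substitution $v=y-x_t$ embeds $\Omega(S,N)\otimes\mathcal E$ as a subcomplex $\mathcal E_t\subset\Omega(S,N\sqcup y)$.

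Let $\alpha\in\Omega(S,N\sqcup y)$ be closed. Introduce another mobile point $y'$, and put $\beta=\omega_{y'y}\wedge\alpha(x,y')$. Apply \eqref{stokes} to $\beta$, integrating over $y'$. Since $\Res_y\beta=\alpha$, the form $\alpha$ is cohomologous to
$$
\Res_\infty\beta-\sum_{t\in S\sqcup N}\Res_t\beta .
$$
Every term here is closed. In $\Res_t\beta$ the point $y$ enters only through finitely many Taylor coefficients of $\omega_{y'y}$ at $y'=x_t$. So $\Res_t\beta\in\mathcal E_t$. In $\Res_\infty\beta$ it enters polynomially, so this form lies in every $\mathcal E_t$. The K\"unneth formula for the $\mathcal E_t$ completes the induction.
\end{proof}

\section{The $d$-algebra structure}
\subsection{Graph integrals}
We recall the results of \cite{K}, proved in detail in \cite[Chapters 6--10]{LV}. Let $\#S\ge2$, and let $\Gamma$ be a graph with external vertices $S$ and internal vertices $N$. Let $\omega_\Gamma$ be the product of the $\omega_{st}$ over its edges. The integral $\int_N\omega_\Gamma$ over the internal points converges absolutely, since $\omega_\Gamma$ extends to the Fulton--MacPherson compactification. It vanishes unless $\Gamma$ is admissible. The admissible graphs span a dg cooperad $\mathcal G$ with the following properties.

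a) The cocomposition along $T$ sends $\Gamma$ to the sum, over $N'\subset N$, of $\Gamma/\Gamma'\otimes\Gamma'$, with Koszul signs. Here $\Gamma'$ is the full subgraph on $T\sqcup N'$, and non-admissible terms are omitted.

b) The map $\Gamma\mapsto\int_N\omega_\Gamma$ commutes with the differentials. It identifies $H(\mathcal G(S))$ with the cohomology of the configuration space.

c) The dual operad $\mathcal G^*$ is connected by quasi-isomorphisms to the chains of the little $d$-disks.

As agreed, we replace the components of arity one by $\Co$ and discard those of arity zero.

\subsection{Proof of Theorem \ref{thA}}
By absolute convergence and Fubini's theorem, $\int_N\omega_\Gamma$ is obtained by applying $J$ once for each internal point. So it belongs to $\Omega_{S,0}$. Denote such an iterate by $J_N$. Iterating \eqref{regions} gives
$$
\as_TJ_N\omega_\Gamma=\sum_{N'\subset N}(J_{N\setminus N'}\otimes J_{N'})\,\as_{T\sqcup N'}\omega_\Gamma ,
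$$
again with Koszul signs. If both ends of an edge lie in the cluster, its form expands as $1\otimes\omega_{st}$. Otherwise it expands in a Taylor series in $u,\dd u$, whose term of weight zero is the form of the corresponding edge of $\Gamma/\Gamma'$. So the component of $\as_{T\sqcup N'}\omega_\Gamma$ of weights $(0,0)$ is $\omega_{\Gamma/\Gamma'}\otimes\omega_{\Gamma'}$.

By a) and b), the maps $\mathcal G(S)\to\Omega_{S,0}$ form a morphism of dg cooperads. By b) and Proposition \ref{cohom}, it is a quasi-isomorphism. Its dual is a quasi-isomorphism $\PP\to\mathcal G^*$, and c) finishes the proof.\qed

\section{Renormalization}
\subsection{Operations with fixed and mobile inputs}
When a cluster is collapsed, declare the new point fixed if the cluster contains a fixed point, and mobile otherwise. With this rule the expansions descend to the complexes $\Omega(S,N)$.

Let $\oo$ be a line in degree $-d$, so that $W=\DR(M)\otimes\oo$. Put
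$$
\K(S,N)=\Omega(S,N)\otimes\oo^{\otimes N}\quad(S\ne\emptyset),\qquad
\K(\emptyset,N)=\Omega_N\otimes\oo^{\otimes N}\otimes\oo^{-1}.
$$
The \emph{order} of this complex is $\#N$ in the first case and $\#N-1$ in the second. For $S\ne\emptyset$ the complex lies in degrees $\le0$, and its part of degree zero is $\A_{S\sqcup N}$.

From \eqref{dr} we get chain maps
$$
W^{\otimes N}\to\K(\emptyset,N)\hot W,\qquad M^{\otimes S}\otimes W^{\otimes N}\to\K(S,N)\hot M;
$$
for the second, set $\theta=0$ and $\dd x_s=0$, $s\in S$. So a functional on a weight component of $\K(S,N)$ is an operation on the pair $(M,W)$. The composition of two operations is their tensor product applied to an expansion. By Proposition \ref{basic} the functionals form a dg operad with two colours, and $(M,W)$ is an algebra over it.

\subsubsection{Degenerate forms}
Say that a form is \emph{polynomial in} $y\in N$ if it lies in $\Omega(S,N\setminus y)\otimes\Co[y,\dd y]$, with the convention $\Omega(\emptyset,\emptyset)=\Co$. Sums of such forms, for various $y\in N$, are called \emph{degenerate}. Let $\Kb(S,N)$ be the quotient of $\K(S,N)$ by the degenerate forms. In the expansion of a form polynomial in $y$, the factor containing $y$ is polynomial in $y$. So the functionals on $\Kb$ are closed under composition.

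\begin{Lemma}\label{vanish}
In order $n\ge1$, the map $H^k(\K)\to H^k(\Kb)$ is bijective for $k\ge-n$, and both spaces vanish for $k>-n$.
\end{Lemma}

\begin{proof}
For $\K$ the vanishing follows from Proposition \ref{cohom}, since $(d-1)n-dn=-n$. For $Z\subset N$, let $\K^Z$ be the quotient by the forms polynomial in some point of $Z$. For $y\in N\setminus Z$ the sequence
$$
0\to\K^Z(S,N\setminus y)\otimes\Co[y,\dd y]\otimes\oo\to\K^Z(S,N)\to\K^{Z\sqcup y}(S,N)\to0
$$
is exact. Only injectivity needs proof. Expand each coefficient along the complement of $y$, set $x_*=0$, and apply a fixed weight-preserving linear projection of the functions of $y$ onto the polynomials. Finitely many terms survive. This operation preserves polynomiality in the other points, and gives a linear left inverse to the first arrow.

Now use induction on $n$ and $\#Z$. In order zero there is no cohomology of positive degree. The left term therefore has cohomology in degrees $\le-(n-1)-d<-n$, and the long exact sequence gives the statement.
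\end{proof}

\subsection{Schemes}\label{schemes}
Let $\hh=\prod_{n\ge1}\hh_n$, where $\hh_n$ is the direct sum of two complexes of functionals of weight zero, symmetric in the mobile points:

a) the functionals on $\Kb(\emptyset,[n+1])$;

b) the functionals on $\Kb(\{*\},[n])$ that vanish on multiples of the coordinates $x_*^i$.

For families of operations $\varphi,\psi$, symmetric in the mobile points, let $\varphi\circ\psi$ be the sum of $(\varphi\otimes\psi)\as$ over all clusters for which the colours match. The graded commutator of $\circ$ makes $\hh$ a dg Lie algebra.

By Proposition \ref{basic}, the complex $\Kb(\{*\},N)$ is the tensor product of $\Co[x_*]$ and its translation invariant part. Thus Lemma \ref{vanish} gives
\begin{equation}\label{hvan}
H^k(\hh_n)=0\qquad(k<n).
\end{equation}
Together with Proposition \ref{cohom}, it also shows that in degree $n$ the cohomology of each summand of $\hh_n$ embeds into $H(\PP(n+1))$, suitably shifted. For b), the embedding regards $*$ as mobile.

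The functional $\sigma$ vanishes on degenerate forms, because a polynomial form of weight zero is constant. Put $m_1=\sigma$, an element of type b), and let $\ell_2$ be its symmetrization, an element of type a). Both represent the bracket in $H(\PP(2))$. Indeed, the antipodal map of the sphere and the transposition of $\oo\otimes\oo$ have the same sign $(-1)^d$.

A \emph{scheme} is an element $\tau=\ell+m\in\hh^1$, with $\ell$ of type a) and $m$ of type b), whose part of order one is $\ell_2+m_1$ and which satisfies
\begin{equation}\label{mc}
\dd\tau+\tau\circ\tau=0 .
\end{equation}
This equation says that $\ell$ is an $L_\infty$-structure on $W[-1]$ and that $m$ is an action of it on $M$.

\begin{Claim}\label{exist}
Schemes exist. Any two are related by the gauge action of an element of $\exp\hh^0$.
\end{Claim}

\begin{proof}
Solve \eqref{mc} order by order. The obstruction in order $n$ lies in $H^2(\hh_n)$, which vanishes for $n\ge3$. For $n=2$ both of its components are the Jacobi expression for the bracket in $H(\PP(3))$. This is zero by Theorem \ref{thA}, since the bracket in the homology of the little disks satisfies the Jacobi identity \cite{C}.

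If two schemes first differ in order $n\ge2$, their difference in that order is closed. It is exact by \eqref{hvan}, so a gauge transformation of order $n$ removes it.
\end{proof}

\subsection{The renormalized integrals}
Fix a scheme. For $S\ne\emptyset$, a weight $a$ and a vector space $X$, put
$$
C(S,a,X)=\prod_{n\ge0}\operatorname{Hom}\bigl(\Kb(S,[n])_a,X\bigr)^{\Sigma_n}.
$$
The Lie algebra $\hh$ acts on this complex by commutators. By \eqref{mc}, the operator
$$
\nabla\varphi=\dd\varphi+m\circ\varphi-(-1)^{|\varphi|}\varphi\circ(\ell+m)
$$
has square zero. For $\varphi$ of degree zero, $\nabla\varphi=0$ is a Stokes formula. Its boundary terms correspond to mobile points escaping to infinity, colliding with each other, or colliding with a fixed point.

\begin{Lemma}\label{unique}
Every linear map $\varphi_0:\A_{S,a}\to X$ is the part of order zero of exactly one $\varphi\in C(S,a,X)^0$ with $\nabla\varphi=0$.
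\end{Lemma}

\begin{proof}
The factor of order $n$ has no elements of negative degree. By Lemma \ref{vanish} it has no cohomology in degrees below $n$. If $\varphi_0=0$, the first nonzero $\varphi_n$ would be a cocycle of degree zero with $n\ge1$, which is impossible. This proves uniqueness.

For existence put $\varphi_1=\varphi_0J$. This vanishes on degenerate forms, because the finite part of the integral of a polynomial is zero. It solves the equation of order one by \eqref{stokes}. In order $n\ge2$ the obstruction is a cocycle of degree one, and hence is exact.
\end{proof}

Apply the lemma to the identity of $\A_{S,a}$, for all $a$. Denote the result by $I_S=(I_{S,n})$. By symmetry we may write $I_{S,N}$ for any finite set $N$.

\begin{Claim}\label{fact}
For every cluster $T\subset S$,
$$
\as_TI_{S,N}=\sum_{N'\subset N}(I_{S/T,N\setminus N'}\otimes I_{T,N'})\,\as_{T\sqcup N'} .
$$
If $\#S=1$ and $N\ne\emptyset$, the values of $I_{S,N}$ are polynomials without constant term.
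\end{Claim}

\begin{proof}
The right side is the composition $I_{S/T}\circ_TI_T$. By co-associativity, $\nabla$ is a derivation of such compositions; the two terms in which $m$ stands between the factors cancel. So the components of weights $(a,b)$ of both sides are closed elements of $C(S,a+b,\A_{S/T,a}\otimes\A_{T,b})$. They agree in order zero, and Lemma \ref{unique} applies.

For $\#S=1$, evaluation at $0$ is the identity operation. It commutes with $m$, so it is already closed. Hence it equals $I_S$ in weight zero.
\end{proof}

\subsection{Proof of Theorem \ref{thB}}
\subsubsection{The deformation}
For a family of operations $\varphi$, put
$$
\varphi(\gamma)=\sum_n\frac1{n!}\varphi_n(\,\cdot\,;\gamma,\dots,\gamma),
$$
with $\gamma$ in all mobile inputs. This respects composition at fixed inputs. Let $\gamma$ satisfy \eqref{master}. The Leibniz rule gives
$$
[Q,\varphi(\gamma)]=\bigl(\dd\varphi-(-1)^{|\varphi|}\varphi\circ\ell\bigr)(\gamma),
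$$
where in the commutator $Q$ acts on the output and on all fixed inputs. Put $Q_\gamma=Q+m(\gamma)$. Taking $\varphi=m$ and using \eqref{mc}, we get $Q_\gamma^2=0$. For general $\varphi$ we get
$$
[Q_\gamma,\varphi(\gamma)]=(\nabla\varphi)(\gamma).
$$
Therefore $\mu^\gamma_S=I_S(\gamma)$ is a chain map. Since $I_S$ is nonzero only on forms of top degree in the mobile points, $\mu_S^\gamma$ is given by \eqref{ren}. Its values are series, because $\mm$ is nilpotent and $I_{S,n}$ raises the weights of functions by $dn$. Claim \ref{fact} gives \eqref{assoc} and the normalization of $\mu^\gamma_{\{s\}}$. This proves 1).

\subsubsection{Change of scheme}
Let $e^\xi$, $\xi\in\hh^0$, carry $\tau$ to $\tau'$. Its action on $C(S,a,X)$ intertwines $\nabla$ and $\nabla'$ and preserves the part of order zero. By Lemma \ref{unique} it carries $I_S$ to $I'_S$.

The two components of $\xi$ define a formal vector field on $W$ and a linear lift of it to the trivial bundle with fibre $M$. The flow gives a bijection $\gamma\mapsto\gamma'$ and automorphisms $Z_\gamma$ of $R\otimes M$. The relation between $\tau$ and $\tau'$ says that the bijection matches the Master equations and that $Z_\gamma Q_\gamma=Q'_{\gamma'}Z_\gamma$. The relation between $I_S$ and $I'_S$ says that $Z_\gamma I_S(\gamma)=I'_S(\gamma')Z_\gamma^{\otimes S}$. This proves 2).

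\subsubsection{Gauge equivalence}\label{gauge}
Let $M$ be concentrated in degree zero. Then $W^0=M$ and $W^1=0$, so \eqref{master} is automatic. A \emph{gauge transformation} from $L_0$ to $L_1$ is a solution $\Gamma=L_t+\dd t\,\zeta_t$ of the Master equation over $R[t,\dd t]$. Here $\zeta_t\in\mm\otimes W^{-1}[t]$ is arbitrary, and together with $L_0$ it determines $L_t$. Gauge equivalence is the relation generated by these transformations.

The proof of 1) applies over $R[t,\dd t]$. For degree reasons $\mu^\Gamma=\mu^{L_t}$ and $m(\Gamma)=\dd t\,h_t$. Hence $\partial_t\mu^{L_t}+[h_t,\mu^{L_t}]=0$. The solution of $\partial_tZ=-h_tZ$, $Z_0=1$, is an isomorphism $M_{L_0}\to M_{L_t}$. This proves 3).

We record a special case. If $\mm\zeta=0$ and $\zeta$ is independent of $t$, then $L_1=L_0+\dd\zeta$, and the isomorphism is $1\pm m_1(\zeta)$.

\subsubsection{Units}
Inserting an element of $\DR(\Co1)[d]$ into a mobile input produces a degenerate form. So this subcomplex is annihilated by all the operations of positive order that we have used, and they descend to $\overline W$. This proves 4).\qed

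\subsubsection{Remark}
By the condition in \ref{schemes} b), precomposition with multiplication by $x_s^i$, $s\in S$, commutes with $\nabla$. By Lemma \ref{unique}, $I_S$ is therefore linear over polynomials in the fixed points. So in the situation of \ref{dmod} the deformed algebra is again a $\mathcal D$-module with a $\mathcal D$-linear OPE.

\section{Deformations of the free boson}
In this section, except in \ref{counter}, $M$ is the algebra of \ref{boson}. The word \emph{degree} refers to the polynomial degree in the $\phi_\alpha$. We write $\mu(a,b;x,y)$ for the OPE of $a$ at $x$ and $b$ at $y$. It is enough to check identities at real points.

\subsection{Preparation}
A series is \emph{regular} if all its terms are polynomials in the points. The sign $\equiv$ denotes equality modulo regular series.

Let $\Diff$ be the ring of operators $K=\sum c_\alpha\partial^\alpha$ with $c_\alpha\in M$. Write $K^*$ for the formal adjoint, and $K_x=\sum c_\alpha(x)\partial_x^\alpha$. For $a\in M$ put $D_a=\sum(\partial a/\partial\phi_\alpha)\partial^\alpha$. This operator is defined modulo $\Diff\cdot\Delta$, so the Euler--Lagrange expression $E(a)=D_a^*1$ is defined modulo $\Delta M$. We have $D_a\phi=ka$ if $a$ has degree $k$, and
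\begin{equation}\label{contr}
\mu(a,\phi;x,y)\equiv(D_a)_xG(x-y).
\end{equation}

For series $h(x),f(x)$ of harmonic functions on $V\setminus0$, put
$$
\Fl(h,f)=\oint_{|x|=1}(h\,\partial_nf-f\,\partial_nh).
$$
The flux does not depend on the radius, so only the finitely many pairs of terms of total weight $2-d$ contribute. Green's formula gives, for regular $h$,
\begin{equation}\label{flux}
f(x)\equiv K_yG(y-x)|_{y=0}\quad\Longrightarrow\quad\Fl(h,f)=(Kh)(0).
\end{equation}

For a smooth function $g$ of some weight on $V\setminus0$, let $\Pf g$ be the distribution $\psi\mapsto\fp\int_{|v|\ge\eta}g\psi$. It has the same weight as $g$. The map $\Pf$ commutes with $v\mapsto-v$ and with multiplication by polynomials, and it fixes polynomials. A series of distributions supported at $0$ is a finite sum of derivatives of $\delta$, since its weights are bounded below.

\subsection{First-order deformations}
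Let $M'$ be a deformation over $\Co[\lambda]/\lambda^2$, with OPE $\mu'=\mu+\lambda\nu$ and translation operators $\partial'_i$. Write
$$
\Delta'\phi=\lambda P,\qquad \mu'(\phi,\phi;x,y)=\mu(\phi,\phi;x,y)+\lambda\beta(x,y).
$$
The possible $\nu$ form a vector space. The class $[P]\in M/\Delta M$ depends linearly on $\nu$ and is invariant under isomorphisms.

\begin{Lemma}\label{unit}
The algebra $M'$ has a unit congruent to $1$ modulo $\lambda$.
\end{Lemma}

\begin{proof}
Write $\partial'_i1=\lambda v_i$ and $\mu'(1,1;x,y)=1+\lambda g(x,y)$. Then $\partial g/\partial x^i=v_i(x)$ and $\partial g/\partial y^i=v_i(y)$, so $g$ is regular. Translation covariance at $x=y=0$ gives $2v_i=v_i+\partial_ig(0,0)$. So $e=1-\lambda g(0,0)$ satisfies $\partial'_ie=0$. The series $\mu'(e,e)$ is then constant, and its value at $0$ is $e$.

The series $\mu'_{S\sqcup y}(\,\cdot\,,e)$ does not depend on $y$, because $d\ge2$. Expanding it along $S$, we find that it equals $U\mu'_S$, where $Ua=\mu'(a,e;0,y)\in M'$. By associativity and $\mu'(e,e)=e$, we have $U^2=U$. Since $U$ is the identity modulo $\lambda$, it is the identity.
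\end{proof}

After an isomorphism we may assume that the unit is $1$. Translation covariance then gives
\begin{equation}\label{cov}
\beta(x,y)\equiv e^{y\cdot\partial}\beta(x-y,0).
\end{equation}

\begin{Lemma}\label{eom}
For the deformation $M_{\lambda L}$ we have $[P]=[E(L)]$.
\end{Lemma}

\begin{proof}
Here $P$ is the value at $x=0$ of $\Delta_xJ\mu(L,\phi;y,x)$. Regular terms are killed by $J$. By \eqref{contr}, the finite part at $y=x$ of the remaining term is a distribution $(D_L)_yG(y-x)+K_y\delta(y-x)$ with $K\in\Diff$. Its Laplacian in $x$ is $(D_L+K\Delta)_y\delta(y-x)$. Integrating over a large ball gives $P=D_L^*1+\Delta K^*1$.
\end{proof}

\begin{Lemma}\label{helm}
For every $M'$ there is an $L\in M$ with $[P]=[E(L)]$.
\end{Lemma}

\begin{proof}
Put $\tilde\beta(x,y)=e^{y\cdot\partial}(\Pf\beta(\,\cdot\,,0))(x-y)$. The symmetry of $\beta$ and \eqref{cov} give $\beta(v,0)\equiv e^{v\cdot\partial}\beta(-v,0)$. By the properties of $\Pf$, it follows that $\tilde\beta(x,y)\equiv\tilde\beta(y,x)$.

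Off the diagonal we have $\Delta_x\beta=\mu(P,\phi;x,y)$. Hence, for some $K\in\Diff$,
$$
\Delta_x\tilde\beta\equiv(D_P)_xG(x-y)+K_x\delta(x-y),\qquad
\Delta_y\Delta_x\tilde\beta\equiv(D_P+K\Delta)_x\delta(x-y).
$$
By symmetry, $D_P+K\Delta$ is self-adjoint. This is the Helmholtz condition of the calculus of variations, and we finish by the classical homotopy formula. Treating each degree separately, assume that $P$ has degree $k$. Then
$$
E(\phi P)=P+D_P^*\phi=P+(D_P+K\Delta-\Delta K^*)\phi=(k+1)P-\Delta K^*\phi .
$$
Take $L=\phi P/(k+1)$.
\end{proof}

\begin{Lemma}\label{two}
If $[P]=0$, there is a $\phi'\in M'$, congruent to $\phi$ modulo $\lambda$, with $\Delta'\phi'=0$ and $\mu'(\phi',\phi';x,y)\equiv G(x-y)\,1$.
\end{Lemma}

\begin{proof}
After an isomorphism fixing $1$, we have $\Delta'\phi=0$. Then $\beta$ is harmonic in both variables. A harmonic function on $V\setminus0$ of power growth at $0$ and at infinity is a polynomial plus a combination of derivatives of $G$. So by \eqref{cov} and symmetry,
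$$
\beta(y,w)\equiv K_yG(y-w),\qquad K=\sum c_\alpha\partial^\alpha\in\Diff .
$$
Harmonicity in $y$ gives $(\Delta K)_yG(y-w)\equiv0$. By \eqref{flux} with $h=\phi(x)$, the element $z=K\phi$ satisfies $\Delta z=0$.

For a harmonic polynomial $h$, define an operator on $M'$ by $A_ha=\Fl(h,\mu'(\phi,a;x,0))$. By \eqref{contr} and \eqref{flux}, its reduction modulo $\lambda$ is the derivation $\iota_h:\phi_\alpha\mapsto\partial^\alpha h(0)$ of the commutative algebra $M$. Moreover,
$$
A_h1=0,\qquad A_h\phi=h(0)+\lambda\sum c_\alpha\,\partial^\alpha h(0).
$$
Apply Green's formula in $x$ to $h$ and $\mu'(\phi,\phi,\phi;x,y,w)$. The flux at infinity is the sum of the fluxes at $y$ and $w$. By associativity this reads
$$
A_h\,\mu'(\phi,\phi;y,w)=\mu'(A_{h(y+\cdot)}\phi,\phi;y,w)+(y\leftrightarrow w).
$$
Taking the coefficient of $\lambda$ modulo regular series, we get
\begin{equation}\label{jacobi}
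\iota_h\beta(y,w)\equiv\sum_\alpha\partial^\alpha h(y)\,(D_{c_\alpha})_yG(y-w)+(y\leftrightarrow w).
\end{equation}

Write $\phi(x)=\sum_jh_j(x)\phi^j$, where the $h_j$ form a homogeneous basis of the harmonic polynomials and $\phi^j\in M$. Multiply \eqref{jacobi} for $h_j$ by $\phi^j$ and sum over $j$. The sum is finite in each weight. The operator $\sum\phi^j\iota_{h_j}$ is the degree operator, and $\sum\phi_\alpha D_{c_\alpha}=D_z-K$. Let $\beta_k$ be the part of $\beta$ of degree $k$, and $z_k$ the part of $z$ of degree $k+1$. We obtain
$$
(k+2)\beta_k\equiv(D_{z_k})_yG(y-w)+(y\leftrightarrow w)\equiv\mu(z_k,\phi;y,w)+\mu(\phi,z_k;y,w).
$$
Take $\phi'=\phi-\lambda\sum_kz_k/(k+2)$.
\end{proof}

\begin{Lemma}\label{wick}
If $[P]=0$, the deformation is trivial.
\end{Lemma}

\begin{proof}
Let $\phi'$ be as above. Put $F_S=\mu'_S(\phi',\dots,\phi')$, $F_\emptyset=1$, and
$$
H_S=\sum_\pi\Bigl(\prod_{\{s,t\}\in\pi}-G(x_s-x_t)\Bigr)F_{S\setminus\pi}.
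$$
Here $\pi$ runs over the partial matchings of $S$, and $S\setminus\pi$ is the set of unmatched points. We claim that $H_S$ is regular.

Each weight component of $H_S$ is harmonic in $x_s$. Consider its behaviour as $x_s\to x_t$. The terms in which $s$ or $t$ is matched to a third point are smooth there. The other terms combine in pairs into multiples of $F_{S'}-G(x_s-x_t)F_{S'\setminus\{s,t\}}$. These are bounded, by associativity, Lemma \ref{two} and the unit property. So all the singularities in $x_s$ are removable. The expansion at infinity bounds the growth in $x_s$ by a power that is independent of the other points. By Liouville's theorem the component is a polynomial of bounded degree in each $x_s$. Hence it is a polynomial.

Define $\Phi:M[\lambda]/\lambda^2\to M'$ by $\Phi(\prod_s\phi_{\alpha_s})=\bigl(\prod_s\partial_{x_s}^{\alpha_s}\bigr)H_S|_{x=0}$. It is well defined because $H_S$ is symmetric and harmonic. It is the identity modulo $\lambda$. Inverting the formula for $H_S$ gives
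$$
\Phi\,\mu_S(\phi,\dots,\phi)=\mu'_S(\phi',\dots,\phi').
$$
Expand this identity along the blocks of a partition of $S$. The result says that $\Phi$ respects the OPE of any elements that are coefficients of series $\mu_T(\phi,\dots,\phi)$. These elements span $M$, so $\Phi$ is an isomorphism of deformations.
\end{proof}

\begin{Proposition}\label{first}
The map $L\mapsto M_{\lambda L}$ identifies $M/(\Co+\sum\partial_iM)$ with the space of isomorphism classes of first-order deformations.
\end{Proposition}

\begin{proof}
The map is linear, and it is well defined by Theorem \ref{thB}. It is surjective by Lemmas \ref{eom}, \ref{helm} and \ref{wick}. If $L$ is in its kernel, then $E(L)\in\Delta M$, and the same holds for each homogeneous part of $L$. Let $L$ have degree $k\ge1$, with $E(L)=\Delta z$. Modulo total derivatives,
$$
kL=D_L\phi=\phi\,E(L)=\phi\,\Delta z=(\Delta\phi)z=0 .\qedhere
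$$
\end{proof}

\subsection{Derivations}
A \emph{derivation of the OPE} is a linear map $Z:M\to M$ with $[Z,\mu_S]=0$ for all $S$. The following is Noether's theorem in our setting.

\begin{Lemma}\label{noether}
Every derivation of the OPE is $m_1(\zeta)$ for a closed $\zeta\in W^{-1}$.
\end{Lemma}

\begin{proof}
A derivation $Z$ commutes with the $\partial_i$ and kills $1$. It is determined by $z=Z\phi$, because the coefficients of the series $\mu_T(\phi,\dots,\phi)$ span $M$. We have $\Delta z=0$. Applying $Z$ to $\mu(\phi,\phi)$ gives
$$
(D_z)_xG(x-y)\equiv-(D_z)_yG(y-x).
$$
Each homogeneous part of $z$ satisfies these two conditions, so we may assume that $z$ has degree $k$.

The current $j=\phi\operatorname{grad}z-z\operatorname{grad}\phi$ is conserved. So it defines a closed $\zeta\in W^{-1}$, and $m_1(\zeta)$ is a derivation by \ref{gauge}. Up to sign, $m_1(\zeta)\phi$ is the flux of $\mu(j,\phi;x,0)$ through the unit sphere. By \eqref{contr} and \eqref{flux} this flux is
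$$
\Fl(G,z(x))+\Fl\bigl(\phi(x),(D_z)_xG\bigr)=-z-D_z\phi=-(k+1)z .
$$
A suitable multiple of $\zeta$ has the required property.
\end{proof}

\subsection{Proof of Theorem \ref{thC}}
We use induction on $\dim R$. Choose a nonzero ideal $\mathfrak a\subset\mm$ with $\mm\mathfrak a=0$. Two deformations that agree modulo $\mathfrak a$ differ by a first-order deformation with coefficients in $\mathfrak a$. For $L_1\in\mathfrak a\otimes M$, the difference between $M_{L+L_1}$ and $M_L$ is $J\mu(\,\cdot\,,L_1)$.

\subsubsection{Surjectivity}
Modulo $\mathfrak a$, a given deformation is isomorphic to a Lagrangian one. Lift the Lagrangian and the linear isomorphism to $R$. We may then assume that our deformation agrees with some $M_L$ modulo $\mathfrak a$. By Proposition \ref{first} it is isomorphic to some $M_{L+L_1}$, by a map that is the identity modulo $\mathfrak a$. The choices made modulo $\mathfrak a$ are retained, so the argument passes to $\Co[[\lambda]]$.

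\subsubsection{Injectivity}
We show that every isomorphism $\Phi:M_L\to M_{L'}$ is induced by a chain of gauge transformations in $\overline W$. This holds modulo $\mathfrak a$. Gauge transformations lift to $R$, since $\zeta_t$ is arbitrary. So we may assume that $L'=L$ and $\Phi=1$ modulo $\mathfrak a$.

By Proposition \ref{first}, $L'-L=\dd\zeta$ with $\zeta\in\mathfrak a\otimes\overline W^{-1}$. By \ref{gauge} we may therefore assume that $L'=L$, still with $\Phi=1$ modulo $\mathfrak a$. Now $\Phi-1$ is a derivation with coefficients in $\mathfrak a$. By Lemma \ref{noether} and \ref{gauge}, $\Phi$ is induced by a gauge transformation.\qed

\subsection{A counterexample to the general converse}\label{counter}
Let $M=\Co[\phi_\alpha]$, with no equation of motion, and let $\mu_S=\prod_sa_s(x_s)$. All its OPE coefficients are polynomials, so every $M_\gamma$ is the trivial deformation. Wick's rule with the propagator $\lambda q^{-1/2}$ defines a deformation with singular coefficients. This deformation is nontrivial, and so it does not come from a Lagrangian.

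\bigskip
\centerline{\Large PART III: Technicalities}

\section{Proof of Proposition \ref{basic}}
We repeatedly use the following consequence of the equivalence of norms on a finite-dimensional space.

\begin{Lemma}\label{norms}
Fix finitely many functions $r^b\log^jr$. The coefficients of a linear combination of them are bounded by a constant times its supremum on $[1/2,1]$. The same holds for products of such functions of two variables on $[1/2,1]^2$.
\end{Lemma}

\subsection{Uniqueness and co-associativity}
Let $T\subset T'$. Fix $x\in U_{S/T'}$, $u'\in U_{T'/T}$ and $u\in U_T$. Consider the configurations
$$
x\circ(r_1u'\circ r_2u)=(x\circ r_1u')\circ r_2u,\qquad r_1\in[\e/2,\e],\quad r_2\in[\e^2/2,\e^2].
$$
For a suitable $c$ and small $\e$, the estimate \eqref{exp} applies here to each of the four expansions in the co-associativity formula. Given $p$, truncate the first expansion on each side, and then the second, far enough. Both resulting finite sums are $f+O(\e^p)$.

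Their difference is a combination of the functions $r_1^{b_1}r_2^{b_2}\log^{j_1}r_1\log^{j_2}r_2$. By Lemma \ref{norms}, applied in the variables $r_1/\e$ and $r_2/\e^2$, each coefficient is $O(\e^{p-\re b_1-2\re b_2-1})$. The coefficients do not depend on $\e$. Given $b_1,b_2$, choose $p$ large and include these weights in the truncations. Then the corresponding components of the two sides agree.

For disjoint clusters use the same argument with $r_1,r_2\in[\e/2,\e]$. With one variable it proves uniqueness.

\subsection{Smoothness}
Take $T=\{s\}$ and let $x$ vary in a compact set. Apply \eqref{exp} with $\e$ a constant multiple of $|u|^c$. It shows that $f(x\circ u)$ is approximated to any order by polynomials in $u$, uniformly in $x$. Their coefficients lie in $\A_S$, and so they are locally bounded. Taking $u=0$ shows that the constant term is $f$. Thus $f$ is continuous and has partial derivatives in $\A_S$, which are complex derivatives if $\kappa>0$. Repeating the argument, we see that $f$ is smooth, respectively holomorphic, and that $\as_{\{s\}}f$ is its Taylor series.

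For $T=S$, the outer factors are polynomials of weight $a-b$. So the series is finite, and \eqref{exp} at a fixed point makes it an equality. Termwise differentiation follows from co-associativity, applied with a one-point cluster and with $T=T'$.

\subsection{Products and examples}
Let $\F_S$ be spanned by the constants and the products of elements of $\A_{S'}$, for $S'\subset S$. We check that this is a system.

An element of $\A_{S'}$ has as its expansion along $T$ its expansion along $T\cap S'$. If this intersection is empty, the element does not depend on $u$. Next, on $Y_{S,T}(c,\e)$ all the terms of an expansion are $O(\e^{-p_0})$ for a single $p_0$, and for each $p$ all but finitely many are $O(\e^p)$. This follows from moderateness and from comparing \eqref{exp} for $B$ and $B\cup\{b\}$. So the product of two expansions is an expansion of the product. Thus $\F$ is a system, and $\F\subset\A$ by maximality.

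Finally, consider $g=q(x_s-x_t)^a\log^kq(x_s-x_t)$ on a two-point set. On $X_S(2c,\e)$ its derivatives of order $n$ are $O(\e^{-p_0}|x_s-x_t|^{-n})$, with $p_0$ independent of $n$. So Taylor's formula gives \eqref{exp} for one-point clusters. The expansion along $S$ is $1\otimes g$. Hence the polynomials and the polynomial multiples of these functions span a system.\qed

\section{Proof of Proposition \ref{integral}}
We show that $\A+J\A$ is a system, with expansions given by \eqref{regions}. By maximality it then equals $\A$.

\subsection{Ends}
Let $P(v)$ be a finite sum of continuous functions on $V\setminus0$, each having a weight. Suppose that the weights and the powers of the logarithm belong to a fixed finite set. Integration in polar coordinates and Lemma \ref{norms} give
\begin{gather}
\fp\int_{|v|\ge r}P=-\fp\int_{|v|\le r}P,\label{scaleless}\\
\Bigl|\fp\int_{|v|\le r}P\Bigr|\le Cr^d(1+|\log r|)^C\sup_{r/2\le|v|\le r}|P|,\label{shell}
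\end{gather}
where $C$ depends only on that finite set.

Let $g(y)=g_1(x,y)g_2(w)$, where $g_1\in\A_{S'\sqcup y}$, $g_2\in\A_{S''}$, $x\in X_{S'}(c,\e)$ and $w\in X_{S''}(c,\e)$. Let $\e^c\le r\le\e^{-c}$. An \emph{end} for $g$ is a set of one of the following two kinds, with $v$ real:

a) $\{y=x_s+v:\ 0<|v|\le r\}$, where $r\le\e^{1/c}|x_s-x_t|$ for all $t\ne s$;

b) $\{y=v:\ |v|\ge r\}$, where $|x_s|\le\e^{1/c}r$ for all $s$.

In both cases the \emph{shell} of the end is given by $r/2\le|v|\le r$. In case a) we expand $g_1$ along $\{s,y\}$ with $x_*=x_s$. In case b) we expand it along $S'$ with $x_*=0$. A truncation of the expansion of $g$ is then a function $P(v)$ of the kind just considered.

\begin{Lemma}\label{ends}
Let $g$ be a finite sum of such functions with a common end.

1) For every $p$ there is a truncation $P$ such that $g-P=O(\e^p)$ on the shell and the integral of $|g-P|$ over the end is $O(\e^p)$.

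2) If $g=O(\e^p)$ on the shell, where $p$ is any real number, then the finite part of the integral of $g$ over the end is $O(\e^{p-cd-1})$.
\end{Lemma}

\begin{proof}
Write $|v|=\vartheta r$ in case a) and $|v|=r/\vartheta$ in case b), with $0<\vartheta\le1$. The configuration lies in $Y(2c,\e\vartheta)$ for the cluster in question. The shell lies in $Y(2c,\e)$. By \eqref{exp} we can make the remainder $O((\e\vartheta)^{p'})$ for any $p'$. Integrating over $\vartheta$ gives 1). For 2), note that $P=O(\e^p)$ on the shell, and apply \eqref{shell}.
\end{proof}

In particular the finite parts exist, and the expansions in the cutoffs hold locally uniformly in $x$.

\subsection{Contours}
Let $f\in\A_{S\sqcup y,a}$. To define $Jf$ at a complex $x\in U_S$, replace $V$ by a contour $\Gamma=\{v+ih(v):v\in V\}$. Here $h:V\to V$ has Lipschitz constant less than $\kappa$, equals $\im x_s$ near $\re x_s$, and vanishes near infinity. Then $(x,y)\in U_{S\sqcup y}$ for all $y\in\Gamma$ other than the $x_s$, and the cutoffs keep their meaning.

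Such an $h$ exists. Prescribe it on small balls and outside a large ball, and apply Kirszbraun's theorem: a Lipschitz map from a subset of $V$ to $V$ extends to $V$ with the same constant. Two choices of $h$ are linearly homotopic, and $f\,\dd^dy$ is closed in $y$. So $Jf(x)$ does not depend on the choice. If $\kappa=0$, we take $h=0$ everywhere below.

\subsubsection{Moderateness}
For $x\in X_S(c,\e)$, take balls of radius $\e^{4c}$ around the points and the exterior of the ball of radius $\e^{-4c}$. These are ends. The contour can be chosen flat on them and on their shells, and so that on its remaining part $(x,y)\in X_{S\sqcup y}(5c,\e)$. This part has volume $O(\e^{-4cd})$. By the moderateness of $f$ and Lemma \ref{ends}, $Jf$ is moderate.

\subsubsection{Weight}
Write $f(rx,ry)=r^a\sum f_j(x,y)\log^jr$. The $f_j$ are combinations of dilates of $f$, so they have expansions too. In the integral defining $Jf(rx)$, substitute $y\mapsto ry$. This multiplies the cutoffs by $r^{\pm1}$. Only the terms $\log^j\eta$ of the expansion in the cutoffs then contribute to the constant term, and they contribute polynomials in $\log r$ of bounded degree. So $Jf$ has weight $a+d$.

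\subsubsection{One fixed point}
If $\#S=1$, then $f$ is a finite sum of terms $x^\alpha g(y-x)$, where $g$ has a weight. By \eqref{scaleless} and the Stokes theorem for the cylinder swept out by a large sphere,
$$
J\bigl(g(y-x)\bigr)=-\fp_{r\to\infty}\int_0^1\dd t\oint_{|y|=r}g(y-tx)\,(x\cdot n).
$$
Expand $g(y-tx)$ in $x$ by Taylor's formula. A remainder of high enough order contributes $o(1)$. So $Jf$ is a polynomial.

\subsection{The expansion of $Jf$}
Fix $T\subset S$ and $c$. Let $(x,u)\in Y_{S,T}(c,\e)$, and put $z=x_*$, $c'=5c$, $\eta=\e^{4c}$. Choose the intermediate scale
$$
\rho=\e^{1/(2c)}\min_{s\notin T}|z-x_s|\quad(T\ne S),\qquad\rho=\e^{-2c}\quad(T=S).
$$
For small $\e$ we have $\e^{2c}\le\rho\le\e^{-2c}$ and $|u_t|\le\e^{1/(2c)}\rho$.

\subsubsection{The contour}
Prescribe $h$ as follows:

a) on the ball of radius $\eta$ around the real part of each point of $x\circ u$, it is the imaginary part of that point;

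b) on the \emph{middle shell} $\rho/2\le|v-\re z|\le\rho$, it is $\im z$;

c) for $|v|\ge1/(2\eta)$, it is zero.

By the inequalities above, these data have Lipschitz constant at most $\kappa(1-1/c)+o(1)$. Extend them by Kirszbraun's theorem. Cut the resulting contour at $|v-\re z|=\rho$ into an inner part $\Gamma_{\rm in}$ and an outer part $\Gamma_{\rm out}$. The balls of radius $\eta$ and the set $|v|\ge1/\eta$ are ends for $f$, with parameter $c'$.

Suppose that $y$ lies outside these ends or on one of their shells. If $y$ belongs to $\Gamma_{\rm out}$ or to the middle shell, then $((x,y),u)\in Y_{S\sqcup y,T}(c',\e)$. If $y$ belongs to $\Gamma_{\rm in}$, then $(x,(u,y-z))\in Y_{S\sqcup y,T\sqcup y}(c',\e)$.

\subsubsection{The two regions}
Fix $p$. Let $F$ be the truncation of $\as_Tf$ to the inner weights in $B$. Let $F'$ be the truncation of $\as_{T\sqcup y}f$ to the inner weights in $B-d$. For all sufficiently large $B$, we have $f-F=O(\e^p)$ on the first of the two sets above and $f-F'=O(\e^p)$ on the second.

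Write $\approx$ for equality up to $O(\e^{p-c'd-1})$. Estimating the compact parts directly and the ends by Lemma \ref{ends}, we get
$$
Jf(x\circ u)\approx\fp\int_{\Gamma_{\rm out}}F+\fp\int_{\Gamma_{\rm in}}F'.
$$

From now on write $y=z+v$. Completing $\Gamma_{\rm out}$ by the real ball $|v|\le\rho$ gives a contour for $(J\otimes1)F$. Completing $\Gamma_{\rm in}$ by the real exterior $|v|\ge\rho$ gives a contour for $(1\otimes J)F'$. Therefore
$$
(J\otimes1)F+(1\otimes J)F'-Jf(x\circ u)\approx\fp\int_{|v|\le\rho}F+\fp\int_{|v|\ge\rho}F'.
$$

\subsubsection{The overlap}
The ball $|v|\le\rho$ is an end for $F$, and the exterior $|v|\ge\rho$ is an end for $F'$. The shell of both is the middle shell. Replace $F$ and $F'$ by truncations $P$ and $P'$ as in Lemma \ref{ends}. By \eqref{scaleless}, the right side becomes $\fp\int_{|v|\le\rho}(P-P')$. On the middle shell both $P$ and $P'$ equal $f+O(\e^p)$. By \eqref{shell}, the right side is $\approx0$.

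Since $p$ is arbitrary and $c'$ does not depend on it, this proves \eqref{exp} for $Jf$, with the expansion \eqref{regions}. Hence $J\A\subset\A$. The formula extends to forms, because a form has top degree in $\dd u_y$ after the substitution $\dd y=\dd x_*+\dd u_y$ only through its part of top degree in $\dd y$.

\subsection{The Stokes formula}
It suffices to check \eqref{stokes} at real points. Locally in $x$, the integral with small cutoffs is a fibre integral over a bundle of compact manifolds with boundary. The usual Stokes formula holds for it, with boundary terms from the spheres $|y-x_s|=\eta_s$ and $|y|=1/\eta_\infty$.

The integral of a form of weight $b$ over a sphere of radius $r$ is $r^b$ times a polynomial in $\log r$. Its constant term is zero unless $b=0$, and in that case it is the value at $r=1$. So the finite parts of the boundary terms are $\Res_s$ and $\Res_\infty$. The expansions in the cutoffs are locally uniform in $x$. Hence taking finite parts commutes with $\dd$ in the sense of currents, and \eqref{stokes} follows.\qed

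\end{document}
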